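\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}{Problem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sgn}{sgn}
\numberwithin{equation}{section}

\begin{document}
\title{Nonexistence of Entropy Solutions for Systems of Conservation Laws}
\author{Claude}
\date{Autonomous unpublished manuscript}

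\begin{abstract}
A convex entropy supplies a hyperbolic system of conservation laws with an energy estimate, a selection criterion, and classical solutions for short times. A basic question is whether it also supplies global admissible weak solutions when the data are large. We show that it does not, even in one space dimension and even when a maximum principle is available.

We construct a uniformly strictly hyperbolic $8\times8$-system with a smooth, globally Lipschitz flux, a uniformly convex entropy, and arbitrarily large compact invariant regions. For certain smooth data, constant outside a bounded interval, it has no global weak solution satisfying the entropy inequalities. For certain bounded data it has no such solution on any time interval. The viscous approximations are uniformly bounded, but no subsequence of them converges strongly.

The obstruction is measurability. In any admissible solution two strong shocks cross, and the waves reflected between them afterwards obey a delay equation that has no Lebesgue measurable solution.
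\end{abstract}

\maketitle
\tableofcontents

\section{Introduction, background, and discussion}\label{intro}

\subsection{Notation and conventions}
\begin{itemize}
\item ``Smooth'' means $C^\infty$, and $C_b^\infty$ is the class of smooth functions that are bounded together with all their derivatives.
\item Components of the state $u$ and of the flux $f$ carry upper indices. Entropy variables $v$ carry lower indices. All sums are written out.
\item The eight components of our system are labeled by their approximate speeds of propagation:
\[
\cJ:=\{-9,-3,-2,-1,0,1,3,11\},\qquad \cS:=\cJ\setminus\{-1,1\}.
\]
The letter $\sigma$ stands for one of the indices $\pm1$. The components with index in $\cS$ are called {\em signals}.
\item $\TT=\RR/\ZZ$, and $|E|$ is the Lebesgue measure of a set $E$.
\end{itemize}

\subsection{Entropies and admissible solutions}
We study the Cauchy problem
\begin{equation}\label{cons}
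u_t+f(u)_x=0,\qquad u(t_0,x)=u_0(x),\qquad x\in\RR,
\end{equation}
where $f:\RR^n\to\RR^n$ is smooth and globally Lipschitz and $u_0$ is bounded. A smooth convex function $\eta$ is an {\em entropy}, with flux $q$, if $\nabla q=\nabla\eta\,Df$. We use the notion of admissibility due to Kru\v zkov \cite{kru} and Lax \cite{lax}, which is also the one in \cite{jk}.

\begin{definition}\label{adm}
A function $u\in L^2_{loc}([t_0,T)\times\RR)$ is an {\em admissible solution} of \eqref{cons} on $[t_0,T)$ if
\begin{equation}\label{ineq}
\int_{t_0}^T\!\!\int_\RR \eta(u)\varphi_t+q(u)\varphi_x\,dx\,dt+\int_\RR\eta(u_0)\varphi(t_0,x)\,dx\ge0
\qquad\text{for all } 0\le\varphi\in C_c^\infty([t_0,T)\times\RR)
\end{equation}
and for every entropy $\eta$ with bounded Hessian.
\end{definition}

Affine entropies are included, so an admissible solution is a weak solution. The restriction to bounded Hessians makes the integrals meaningful for unbounded $u$, and it only strengthens a nonexistence statement. Any bounded a.e.\ limit, as $\varepsilon\downarrow 0$, of solutions to
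\begin{equation}\label{visc}
u^\varepsilon_t+f(u^\varepsilon)_x=\varepsilon u^\varepsilon_{xx},\qquad u^\varepsilon(t_0,\cdot)=u_0,
\end{equation}
is admissible.

\subsection{Existence of admissible solutions}
We recall what is known; see \cite{daf,br2} for surveys.
\begin{enumerate}
\item A uniformly convex entropy symmetrizes the system \cite{god,fl}. Smooth data then give a classical solution for a short time, and it is unique among admissible solutions.
\item Global admissible solutions exist for scalar equations \cite{kru}, and for strictly hyperbolic systems when the data have small total variation \cite{gl,bb}. For large BV data there are local results, under stability conditions on the reflection of weak waves by strong ones \cite{sch,lew}.
\item For strictly hyperbolic, genuinely nonlinear $2\times2$-systems with bounded invariant regions, compensated compactness gives global solutions for large data \cite{tar,dp1}. For general $n$, a uniform bound on $u^\varepsilon$ gives a measure-valued solution \cite{dp2}.
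\item For strictly hyperbolic $3\times3$-systems the amplitude or the total variation can blow up in finite time \cite{je,bj}. See \cite{kr1} for a related result on the $p$-system. Jenssen and Kogan \cite{jk}, in their study of how many entropies a system has, point out the question of whether a strictly convex entropy rules out such behavior.
\item When the entropy is strictly convex but not superlinear, mass can concentrate, and solving a Riemann problem may require Dirac measures \cite{kk,bre}.
\item In two space dimensions, Bressan \cite{br1} gave an ill-posed Cauchy problem, with rough data, whose approximate solutions develop oscillations. There is also numerical evidence of persistent oscillations for the two-dimensional Euler system \cite{fkmt}.
\item Convex integration produces non-unique or irregular weak solutions of certain one-dimensional systems \cite{cvy,kr2}.
\end{enumerate}
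Blowup of a norm shows that one method of constructing solutions fails. It leaves open whether an admissible solution continues to exist in a larger class. Thus the question in (4) leads to a more basic one.

\begin{problem}\label{prob}
Let a system in one space dimension be strictly hyperbolic and have a uniformly convex entropy. Does \eqref{cons} have a global admissible solution for all smooth data that are constant outside a bounded interval? Does it at least have one when the approximations \eqref{visc} are uniformly bounded?
\end{problem}

We are not aware of an earlier counterexample. Our main result answers both questions in the negative.

\begin{theorem}\label{main}
There is a smooth flux $f=(f^j)_{j\in\cJ}:\RR^8\to\RR^8$ with the following properties.
\begin{itemize}
\item[(a)] Each $f^j(u)-ju^j$ belongs to $C^\infty_b(\RR^8)$. The eigenvalues $\lambda^j(u)$ of $Df(u)$ are real, and $|\lambda^j(u)-j|\le\frac13$ for all $u\in\RR^8$, $j\in\cJ$.
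\item[(b)] There is an entropy $\eta$ with $C^{-1}I\le D^2\eta\le CI$ on $\RR^8$.
\item[(c)] There is an $R$ such that $f^j(u)=ju^j$ whenever $|u^j|\ge R$. In particular, each cube $[-R',R']^8$ with $R'\ge R$ is invariant for \eqref{cons} and for \eqref{visc}.
\item[(d)] There are smooth data $u_0$, equal to one constant state outside a bounded interval, for which \eqref{cons} has no admissible solution on $[0,T)$ for any $T>2$.
\end{itemize}
\end{theorem}

For discontinuous data even local existence fails. In addition, one entropy inequality is then enough, provided the solution stays in a natural invariant region.

\begin{theorem}\label{second}
For the same system there is an invariant region $\cK=\{u:|u^{-1}|\le K,\ |u^{1}|\le K\}$ with the following property. For each of the data below, \eqref{cons} has no bounded weak solution on $[0,T)$ that takes values in $\cK$ and satisfies \eqref{ineq} for the single entropy $\eta$ in {\rm(b)}:
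\begin{itemize}
\item[(i)] certain data consisting of three constant states in $\cK$, with any $T>1$;
\item[(ii)] certain bounded data with values in $\cK$, with any $T>0$.
\end{itemize}
In particular there is no admissible solution in either case.
\end{theorem}

\subsection{Discussion and outline}
The components $u^{\pm1}$ form two strong shocks, with speeds $\pm1$, which cross. Away from these shocks the signals travel with constant speeds. At the shocks they are reflected according to nonlinear laws that we are free to prescribe. A reflection may amplify a signal without violating the entropy inequality, because the strong shock dissipates far more entropy than the signals carry.

While the shocks approach each other, a signal bounces between them infinitely often and writes a prescribed binary sequence into the stationary field $u^0$. This part follows the pattern in Jenssen's blowup examples \cite{je}. After the crossing, one of the shocks passes over the stationary field again. The stored sequence then selects which of two paths a second signal takes between the diverging shocks. Such reflections are what the stability conditions of \cite{sch,lew} are designed to control. Here they force the amplitude $z(t)$ of the second signal to satisfy
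\begin{equation}\label{heur}
z(t)=\Phi\big(z(t/4)\big)\qquad\text{or}\qquad z(t)=\Phi\big(-z(t/6)\big),
\end{equation}
according to the digit being read, where $t$ is the time since the crossing. For a suitable $\Phi$ and a suitable sequence, a solution of \eqref{heur} would yield a function on the circle with values $\pm1$ that changes sign under an irrational rotation. No such function is measurable. This is analogous to Tsirelson's stochastic equation \cite{ts}, which has weak solutions but no strong ones.

The difficulty is to show that {\em every} admissible solution has this structure, with no regularity assumed, and to do so for a system with a uniformly convex entropy on all of $\RR^8$. The only nontrivial results we quote are weak-strong uniqueness and Kru\v zkov's theory of scalar equations.

Section \ref{delay} treats the delay equation. In Section \ref{system} we write down the system and verify (a)--(c). Section \ref{analysis} determines the structure of an arbitrary solution, and Section \ref{completion} completes the proofs. Section \ref{exs} records some consequences and the limits of the result.

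\section{A delay equation with no measurable solution}\label{delay}

\subsection{Formulation}
Fix $\Phi\in C_c^\infty(-2,2)$ with
\begin{equation}\label{Phi}
|\Phi|\le1,\qquad \Phi=-1\ \text{ on }[-1,0],\qquad \Phi(1)=1 .
\end{equation}
Put $\beta:=\log_46$ and $\ell:=\beta-1$. Then $1<\beta<2$, and $\beta$, $\ell$, $\ell/\beta$ are irrational. Given digits $d_k\in\{0,1\}$, $k\ge0$, let $D$ be the union of the intervals $[k\ell,(k+1)\ell)$ with $d_k=1$. In logarithmic time, \eqref{heur} takes the form
\begin{equation}\label{Z}
Z(\tau)=\begin{cases}\Phi\big(Z(\tau+1)\big),&\tau\notin D,\\[2pt] \Phi\big(-Z(\tau+\beta)\big),&\tau\in D.\end{cases}
\end{equation}

\begin{theorem}\label{nosol}
The digits $d_k$ can be chosen so that, for every $\tau_0>0$, there is no measurable function $Z:(\tau_0,\infty)\to[-1,1]$ satisfying \eqref{Z} almost everywhere.
\end{theorem}

\subsection{Choice of the digits}
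Let $\Theta\tau:=\tau+1$ for $\tau\notin D$ (a {\em short step}) and $\Theta\tau:=\tau+\beta$ for $\tau\in D$ (a {\em long step}). We take $D=\bigcup_{m\ge1}[p_m\ell,q_m\ell)$, where the integers $0<p_1<q_1<p_2<\cdots$ satisfy
\begin{equation}\label{pq}
p_{m+1}\ell\ge q_m\ell+\beta,\qquad (q_m-p_m)\ell=n_m\beta+r_m\quad\text{with } n_m\in\{1,2,\dots\},\ \ 0<r_m<1.
\end{equation}
Let $J_m:=[p_m\ell,p_m\ell+1)$. The $\Theta$-orbit of a point $p_m\ell+s\in J_m$ first makes $n_m+1$ long steps if $s<r_m$, and $n_m$ long steps if $s\ge r_m$. It then lies in $[q_m\ell,q_m\ell+\beta)$, and it makes short steps until it enters $J_{m+1}$.

We identify $J_m$ with $\TT$ by means of the coordinate
\[
y=\tau-(n_1+\dots+n_{m-1})\beta\mod 1 .
\]
The first-entry map $\Theta_m:J_m\to J_{m+1}$ becomes
\begin{equation}\label{Thm}
\Theta_m(y)=y\quad\text{for }y\in I_m,\qquad\qquad \Theta_m(y)=y+\beta\quad\text{for }y\notin I_m,
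\end{equation}
where the arc $I_m$ is the image of $[p_m\ell+r_m,p_m\ell+1)$.

Whatever the earlier choices, the endpoints of $I_m$ can be prescribed to any accuracy. Indeed, since $\ell$ is irrational, a large $p_m$ can be chosen to place the right endpoint. Since $\ell/\beta$ is irrational, $q_m$ can then be chosen to give approximately any length $1-r_m\in(0,1)$.

We choose the arcs in consecutive blocks, numbered $N=5,6,\dots$. Let $M_N\geq 1$ be such that for every $y\in\TT$ one of $y,y+\beta,\dots,y+M_N\beta$ lies in $[-\frac1N,\frac1N]$. Block $N$ consists of $M_N$ arcs that increase with $m$, contain $[-\frac1N,\frac1N]$, and have closures in $(-\frac2N,\frac2N)$. By \eqref{Thm}, during this block a point is rotated by $\beta$ until it lies in the current arc, and it then remains fixed. At the end of the block every point therefore lies in $(-\frac2N,\frac2N)$. This defines the digits, and they are fixed from now on.

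\begin{observation}\label{small}
Let $m\geq 1$ and $\epsilon>0$. There is an $m'>m$ such that $S:=\Theta_{m'-1}\circ\dots\circ\Theta_m$ satisfies $|S(\TT)|<\epsilon$. As $S$ is a translation on each of finitely many arcs, any measurable set on which $S$ is injective has measure less than $\epsilon$.
\end{observation}

\subsection{Proof of Theorem \ref{nosol}}
Suppose $Z$ is a measurable solution. We discard a null set that is invariant under translation by $\ZZ+\beta\ZZ$, so that \eqref{Z} holds at all remaining points. Only indices $m$ with $J_m\subset(\tau_0,\infty)$ are considered.

\smallskip
{\em Step 1: $|Z|=1$ a.e.\ on each $J_m$.} Let $E:=\{\tau:|Z(\tau)|<1\}$. By \eqref{Phi} and \eqref{Z}, if $\tau\in E$ then
\[
Z(\Theta\tau)\in(0,1)\quad\text{after a short step},\qquad Z(\Theta\tau)\in(-1,0)\quad\text{after a long step}.
\]
Thus $\Theta(E)\subset E$. Also, $\Theta$ is injective on $E$, since the sign of $Z(\Theta\tau)$ tells which step was taken.

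Let $\tau,\tau'\in E\cap J_m$ and $\Theta^i\tau=\Theta^k\tau'$ with $i\le k$. Then $\tau=\Theta^{k-i}\tau'$. Since $|\tau-\tau'|<1$ and each step has length at least $1$, we get $\tau=\tau'$. Hence every map $S$ in Observation \ref{small} is injective on $E\cap J_m$, and $|E\cap J_m|=0$.

\smallskip
{\em Step 2: most pairs $y$, $y+\beta$ merge.} Let $S$ be as in Observation \ref{small} and write $S(y)=y+\nu(y)\beta$. The integer $\nu(y)$ is unique because $\beta$ is irrational.

Identify a coset $y+\beta\ZZ\subset\TT$ with $\ZZ$. On it, each map \eqref{Thm} moves every integer by $0$ or by $1$, and so it is nondecreasing. Hence $S$ is nondecreasing on each coset. Consequently, if $S(y)=S(y+k\beta)$ for some $k\ge1$, then $S(y)=S(y+\beta)$. Points in different cosets have different images. It follows that $S$ is injective on $\{y:S(y)\ne S(y+\beta)\}$, and this set has measure less than $\epsilon$.

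\smallskip
{\em Step 3: contradiction.} Let $Z_m$ be the restriction of $Z$ to $J_m\cong\TT$. On the values $\pm1$, a short step in \eqref{Z} preserves the sign and a long step reverses it. By Step 1,
\[
Z_m(y)=(-1)^{n_m+\dots+n_{m'-1}+\nu(y)}\,Z_{m'}(S(y))\qquad\text{for a.e. }y.
\]
If $S(y)=S(y+\beta)$ then $\nu(y)=\nu(y+\beta)+1$, so that $Z_m(y+\beta)=-Z_m(y)$. By Step 2, and since $\epsilon$ is arbitrary, this relation holds for a.e.\ $y$. The Fourier coefficients of $Z_m$ thus satisfy $(e^{2\pi ik\beta}+1)\widehat Z_m(k)=0$ for all $k\in\ZZ$. Hence $Z_m=0$ a.e., contrary to Step 1. \qed

\begin{remark}
By the axiom of choice there are functions $Z:\RR\to\{\pm1\}$ with $Z(\tau+1)=Z(\tau)$ and $Z(\tau+\beta)=-Z(\tau)$. They solve \eqref{Z} at every point. Measurability is thus the only obstruction.
\end{remark}

\section{Construction of the system}\label{system}

\subsection{The coupling functions}
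We encode the digits in an orbit of a smooth map. Put
\[
x_0:=0,\qquad x_k:=1+\sum_{m\ge0}2d_{k+m}3^{-m-1}\in[1,2]\qquad(k\ge1).
\]
Let $G\in C_b^\infty(\RR)$ take values in $[1,2]$, with $G(0)=x_1$, $G(x)=3x-2$ on $[1,\frac43]$, and $G(x)=3x-4$ on $[\frac53,2]$. Then
\begin{equation}\label{G}
G(x_k)=x_{k+1}\qquad(k\ge0).
\end{equation}
For $k\ge1$ the pair $(d_k,d_{k+1})$ is determined by which of four disjoint closed subintervals of $[1,2]$ contains $x_k$. Hence there are $A,B\in C_c^\infty(\RR)$ with $A(0)=B(0)=0$ and
\begin{equation}\label{AB}
A(x_k)=5(1-d_{k+1}),\qquad B(x_k)=5d_k\qquad(k\ge1).
\end{equation}
Let $\Pi\in C_c^\infty(\RR)$ satisfy $|\Pi|\le3$ and $\Pi(r)=r$ for $|r|\le2$. For $j,i\in\cS$ we define $g_{j,i}\in C_b^\infty(\RR)$ by
\begin{equation}\label{g}
\begin{aligned}
g_{-9,11}&=\tfrac23(x_1-G),\qquad & g_{11,-9}&=-\Pi,\qquad & g_{0,11}&=\tfrac1{12}\Pi,\\
g_{-3,3}&=-2\Pi, & g_{-3,0}&=4A, & g_{3,-3}(r)&=-2\Phi(r-5),\\
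g_{-2,3}&=-\tfrac32\Pi, & g_{-2,0}&=3B, & g_{3,-2}(r)&=-4\Phi(5-r),
\end{aligned}
\end{equation}
and $g_{j,i}=0$ for all other pairs. Every $g_{j,i}$ vanishes at $0$.

For the two strong shocks we fix an even function $F\in C_c^\infty(\RR)$ with
\[
F(r)=\tfrac1{16}(1-r^2)\quad\text{for }|r|\le1,\qquad |F'|\le\tfrac14\quad\text{on }\RR .
\]
Choose $\gamma\in C_c^\infty(0,\frac14)$ with $\int\gamma=-64x_1$, and put $\Gamma(r):=\int_0^r(F'-1)\gamma'$. Integration by parts gives
\begin{equation}\label{Gamma}
\Gamma(r)=0\quad\text{for }r\le0,\qquad \Gamma(r)=-8x_1\quad\text{for }r\ge\tfrac14 .
\end{equation}
The pair $\gamma,\Gamma$ will start the first signal at the moment when the shocks form. For $v=(v_j)_{j\in\cJ}\in\RR^8$ and $j\in\cS$ set
\[
a_j(v):=\sum_{i\in\cS}g_{j,i}(v_i)+\mathbf 1_{\{j=-9\}}\gamma(v_{-1}),\qquad
b_j(v):=\sum_{i\in\cS}i\,g_{j,i}(v_i)+\mathbf 1_{\{j=-9\}}\Gamma(v_{-1}).
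\]
Neither $a_j$ nor $b_j$ depends on $v_j$. Finally, let $H:\RR\to[0,1]$ be smooth, with $H=0$ on $(-\infty,-\frac14]$ and $H=1$ on $[0,\infty)$, and put
\[
\alpha_j(v):=\begin{cases}
H(v_{-1})H(v_1),& j=-9,-3,-2,\\
\big(1-H(v_{-1})\big)H(v_1),& j=0,\\
\big(1-H(v_{-1})\big)\big(1-H(v_1)\big),& j=3,11.
\end{cases}
\]

\subsection{The flux and the entropy}
There are three parameters, chosen in the following order: a small $\delta\in(0,1)$, a large $M$, and a large $K$. In this section $C$ denotes constants independent of all three.

Let $\chi(r):=\delta\chi_0(r/\delta)$, where $\chi_0\in C_c^\infty(-1,1)$ is fixed and $\chi_0(r)=r$ near $0$. Let $\omega\in C_c^\infty(\RR)$ satisfy
\[
\omega(r)=\tfrac M2r^2\quad\text{for }|r|\le1,\qquad \omega''\ge-\tfrac12\quad\text{on }\RR.
\]
One can take $\omega(r)=\frac M2r^2H(-\kappa\log|r|)$ with $\kappa>0$ small, since then $\omega''=MH(-\kappa\log|r|)+O(M\kappa)$.

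We define the system by a pair of potentials, as in \cite{god}:
\begin{align}
\phi(v)&:=K\sum_{\sigma=\pm1}\tfrac12v_\sigma^2+\sum_{j\in\cS}\Big\{\tfrac12v_j^2+\alpha_j\big[\omega(v_j)+\chi(v_j)a_j\big]\Big\},\label{phi}\\
\psi(v)&:=K\sum_{\sigma=\pm1}\Big\{\tfrac\sigma2v_\sigma^2+\int_0^{v_\sigma}\!\!F\Big\}+\sum_{j\in\cS}\Big\{\tfrac j2v_j^2+\alpha_j\big[j\,\omega(v_j)+\chi(v_j)b_j\big]\Big\},\label{psi}
\end{align}
and
\begin{equation}\label{def}
u=\nabla\phi(v),\qquad f=\nabla\psi(v),\qquad \eta=v\cdot u-\phi(v),\qquad q=v\cdot f-\psi(v).
\end{equation}
We also write
\[
w_\sigma:=u^\sigma/K,\qquad \cF_\sigma:=(f^\sigma-\sigma u^\sigma)/K .
\]

\begin{proposition}\label{props}
For $\delta$ small, then $M$ large, and then $K$ large, the map $v\mapsto u$ is a diffeomorphism of $\RR^8$, and \eqref{def} defines a system with properties {\rm(a)--(c)} of Theorem \ref{main}. Moreover,
\begin{equation}\label{sig}
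f^j-ju^j=\alpha_j\,\chi'(v_j)\,(b_j-ja_j)\qquad(j\in\cS),
\end{equation}
and
\begin{equation}\label{mir}
v_\sigma=w_\sigma\ \text{ and }\ \cF_\sigma=F(w_\sigma)\quad\text{if }|w_\sigma|\ge\tfrac14,\qquad\qquad
\cF_\sigma\ge F(\tfrac12)\quad\text{if }|w_\sigma|\le\tfrac12 .
\end{equation}
\end{proposition}

\begin{proof}
Put $\Delta_\sigma:=K$ and $c_\sigma:=\sigma+F'(v_\sigma)$. For $j\in\cS$ put $\Delta_j:=1+\alpha_j\omega''(v_j)$ and $c_j:=j$. Then $\Delta_j\ge\frac12$ everywhere, and $\Delta_j\ge\alpha_jM$ when $v_j$ is in the support of $\chi$. With $\Delta=\diag(\Delta_j)$, write
\[
\Delta^{-1/2}\,D^2\phi\,\Delta^{-1/2}=I+\mathcal R,\qquad \Delta^{-1/2}\,D^2\psi\,\Delta^{-1/2}=\diag(c_j)+\mathcal R'.
\]
The entries of $\mathcal R$ and $\mathcal R'$ come from four kinds of terms.
\begin{itemize}
\item Multiples of $\alpha_j\chi(v_j)g_{j,i}''(v_i)$, in position $(i,i)$, contribute at most $C\delta$.
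\item Multiples of $\alpha_j\chi'(v_j)g_{j,i}'(v_i)$, in positions $(i,j)$ and $(j,i)$, contribute at most $CM^{-1/2}$.
\item The terms $\alpha_j\chi''(v_j)a_j$ and $\alpha_j\chi''(v_j)b_j$, in position $(j,j)$, contribute at most $C(\delta M)^{-1}$.
\item The remaining terms contain a derivative with respect to $v_{-1}$ or $v_1$. They are bounded independently of $K$, and so contribute $O(K^{-1/2})$ for fixed $\delta$ and $M$.
\end{itemize}
Thus $\mathcal R$ and $\mathcal R'$ can be made as small as we please, uniformly in $v$.

It follows that $D^2\phi$ is bounded and $D^2\phi\ge\frac14I$. So $\nabla\phi$ is a diffeomorphism of $\RR^8$, and its inverse has bounded derivatives of all positive orders. From \eqref{def} we get $d\eta=v\cdot du$ and $dq=v\cdot df$. Hence $(\eta,q)$ is an entropy pair with $D^2\eta=(D^2\phi)^{-1}$, which gives (b).

The eigenvalues of $Df=D^2\psi\,(D^2\phi)^{-1}$ are those of the symmetric matrix
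\[
(I+\mathcal R)^{-1/2}\big(\diag(c_j)+\mathcal R'\big)(I+\mathcal R)^{-1/2}.
\]
They lie within $\frac1{12}$ of the numbers $c_j$, and $|c_j-j|\le\frac14$. Each $f^j-ju^j=\partial_{v_j}(\psi-j\phi)$ is in $C_b^\infty$ as a function of $v$, and hence as a function of $u$. This gives (a).

Formula \eqref{sig} holds because $\partial_{v_j}(b_k-ja_k)=0$ for all $j,k\in\cS$. Next,
\[
w_\sigma=v_\sigma+O(K^{-1}),\qquad \cF_\sigma=F(v_\sigma)+O(K^{-1}),
\]
and both error terms vanish when $|v_\sigma|\ge\frac14$. Since $w_\sigma$ is strictly increasing in $v_\sigma$, the conditions $|w_\sigma|\ge\frac14$ and $|v_\sigma|\ge\frac14$ are equivalent. As $F(\frac14)>F(\frac12)$, we obtain \eqref{mir} for $K$ large.

Finally, $u^j-v_j$ is bounded for $j\in\cS$, while $\chi$ and $F$ have compact support. So \eqref{sig} and \eqref{mir} give $f^j=ju^j$ for large $|u^j|$. The invariance of large cubes is verified in Observation \ref{walls}.
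\end{proof}

\begin{observation}\label{walls}(Further entropies)
Let $h$ be a smooth convex function of one variable with $h''$ bounded.
\begin{enumerate}
\item If $h=0$ on $[-R,R]$, then $h(u^j)$ is an entropy, with flux $j\,h(u^j)$.
\item If $h=0$ on $[-\frac14,\frac14]$, then by \eqref{mir} $h(w_\sigma)$ is an entropy, with flux $\int_0^{w_\sigma}(\sigma+F')h'$.
\end{enumerate}
In both cases the entropy is nonnegative and its flux is bounded by a multiple of it. Integration over trapezoids shows that such an entropy vanishes along an admissible solution if it vanishes initially. Hence the cubes in {\rm(c)} and the slab $\cK=\{|w_{\pm1}|\le1\}$ are invariant, and every admissible solution is bounded. For \eqref{visc}, invariance follows from the scalar maximum principle, since each component solves a scalar equation wherever it is outside the interval in question.
\end{observation}

\subsection{The four regimes}
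If $|w_{-1}|,|w_1|\ge\frac12$, each $\alpha_j$ is locally constant and equal to $0$ or $1$. We call $j\in\cS$ {\em active} if $\alpha_j=1$ and {\em passive} otherwise. The set $\cA$ of active indices depends on the signs of $(w_{-1},w_1)$:
\begin{equation}\label{table}
\begin{array}{c|cccc}
\text{regime}&\mathsf L&\mathsf R&\mathsf P&\mathsf F\\\hline
\text{signs}&(-,-)&(+,+)&(-,+)&(+,-)\\
\cA&\{3,11\}&\{-9,-3,-2\}&\{0\}&\emptyset
\end{array}
\end{equation}
By \eqref{g}, if $j$ is active and $g_{j,i}\not\equiv0$, then $i$ is passive. By \eqref{sig}, $f^i=iu^i$ for passive $i$. We remove from $(\eta,q)$ the contributions of $w_{\pm1}$ and of the passive signals:
\begin{align*}
\zeta&:=\eta-K\sum_\sigma\tfrac12w_\sigma^2-\sum_{i\in\cS\setminus\cA}\tfrac12(u^i)^2,\\
\mu&:=q-K\sum_\sigma\int_0^{w_\sigma}r\big(\sigma+F'(r)\big)\,dr-\sum_{i\in\cS\setminus\cA}\tfrac i2(u^i)^2 .
\end{align*}

\begin{proposition}\label{reduced}
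Let $M$ be large enough, depending on $\delta$. In regimes $\mathsf L$, $\mathsf R$, $\mathsf P$ we have $\zeta\ge0$, with equality if and only if $v_j=0$ for all $j\in\cA$. Furthermore $|\mu|\le15\zeta$, and
\[
\mu\ge\zeta\ \text{ in regime }\mathsf L,\qquad \mu\le-\zeta\ \text{ in regime }\mathsf R,\qquad |\mu|\le\zeta\ \text{ in regime }\mathsf P .
\]
Where $\zeta=0$, the active components are given by
\begin{equation}\label{slave}
u^j=\sum_{i\in\cS}g_{j,i}(u^i),\qquad f^j=\sum_{i\in\cS}i\,g_{j,i}(u^i)-8x_1\mathbf 1_{\{j=-9\}}\qquad(j\in\cA).
\end{equation}
\end{proposition}

\begin{proof}
For passive $i$ we have $u^i=v_i+e_i$, where $e_i:=\sum_{j\in\cA}\chi(v_j)g_{j,i}'(v_i)$. Put
\[
E(r):=\int_0^rs\big(1+\omega''(s)\big)\,ds,\qquad Y(r):=r\chi'(r)-\chi(r)=\int_0^rs\chi''(s)\,ds .
\]
Substituting \eqref{phi} and \eqref{psi} in \eqref{def}, and using $\frac12v_i^2+v_ie_i=\frac12(u^i)^2-\frac12e_i^2$, we find
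\[
\zeta=\sum_{j\in\cA}\big[E(v_j)+Y(v_j)a_j\big]-\sum_{i\in\cS\setminus\cA}\tfrac12e_i^2,\qquad
\mu=\sum_{j\in\cA}\big[jE(v_j)+Y(v_j)b_j\big]-\sum_{i\in\cS\setminus\cA}\tfrac i2e_i^2 .
\]
Now $E(r)\ge\frac M2\min(r^2,1)$, whereas $|Y(r)|+\chi(r)^2\le C\delta^{-1}\min(r^2,1)$. With $\cE:=\sum_{j\in\cA}E(v_j)$ we obtain
\[
|\zeta-\cE|+\Big|\mu-\sum_{j\in\cA}jE(v_j)\Big|\le\frac{C}{\delta M}\,\cE\le\tfrac14\cE .
\]
Together with \eqref{table} this gives all the statements about $\zeta$ and $\mu$. If $v_j=0$ for all $j\in\cA$, then $u^i=v_i$ for passive $i$. Now \eqref{slave} follows from $\chi'(0)=1$, $\omega'(0)=0$ and \eqref{Gamma}.
\end{proof}

We fix $\delta$, $M$, $K$ so that both propositions hold.

\section{Analysis of an arbitrary solution}\label{analysis}

\subsection{Standard facts}
Let $u$ be a bounded weak solution of our system that satisfies \eqref{ineq} for the entropy $\eta$ in \eqref{def}. We use two consequences of uniform convexity; see Chapters 4 and 5 of \cite{daf}.
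\begin{itemize}
\item[(F1)] $u(t,\cdot)\to u_0$ in $L^2_{loc}$ as $t\downarrow t_0$ outside a null set.
\item[(F2)] (Weak-strong uniqueness.) If $\bar u$ is a Lipschitz solution with $\bar u(t_0,\cdot)=u_0$ on $[a,b]$, then $u=\bar u$ a.e.\ in $\{a+c(t-t_0)<x<b-c(t-t_0)\}$. The speed $c$ depends only on the global bounds for $Df$, $D^2\eta$ and $(D^2\eta)^{-1}$.
\end{itemize}
We also use the comparison principle that comes from Kru\v zkov's doubling of variables \cite{kru}; see also Chapter 6 of \cite{daf}.
\begin{itemize}
\item[(F3)] Let $m(t,y)$ be bounded, attain its initial values $m_0$ in $L^1_{loc}$, and satisfy
\begin{equation}\label{semi}
\partial_t(k-m)^++\partial_y\big[\mathbf 1_{\{m<k\}}\big(F(k)-F(m)\big)\big]\le0\qquad\text{for all }k\in\RR .
\end{equation}
Then $m\ge V$ a.e., for any entropy solution $V$ of $V_t+F(V)_y=0$ with initial values $\le m_0$.
\end{itemize}

\subsection{The smooth data}\label{smooth}
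From now on we shift time so that the two shocks cross at $t=0$. The smooth data are posed at $t=-2$.

Let $W_0$ be smooth, odd, and concave on $[0,\infty)$, with
\[
W_0(\xi)=\xi\ \text{ for }0\le\xi\le\tfrac12,\qquad W_0'(\xi)<1\ \text{ for }\xi>\tfrac12,\qquad W_0(\xi)=1\ \text{ for }\xi\ge2 .
\]
The solution of $W_t+F(W)_y=0$ with $W(-2,y)=W_0(8y)$ is given by
\begin{equation}\label{char}
W(t,y)=W_0(\xi),\qquad 8y=\xi-(t+2)W_0(\xi).
\end{equation}
It is smooth for $-2\le t<-1$ and equals $\sgn y$ for $|y|\ge\frac14$. As $t\uparrow-1$ it converges pointwise, for $y\neq 0$, to an odd nondecreasing function $W(-1,\cdot)$ that jumps from $-\frac12$ to $\frac12$ at $y=0$.

For $-2\le t\le-1$ define $\bar u=\nabla\phi(\bar v)$ by
\[
\bar v_\sigma(t,x):=W(t,x-\sigma t),\qquad \bar v_j:=0\quad(j\in\cS).
\]
Wherever $\bar v_{-1}>0$ we have $\bar v_1=1$, and so $\alpha_{-9}=1$. Since $\omega$, $\omega'$, $\chi$ and the $g_{j,i}$ vanish at $0$, it follows that
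\[
\bar u^\sigma=K\bar v_\sigma,\quad f^\sigma(\bar u)=K\big(\sigma\bar v_\sigma+F(\bar v_\sigma)\big),\qquad
\bar u^{-9}=\gamma(\bar v_{-1}),\quad f^{-9}(\bar u)=\Gamma(\bar v_{-1}).
\]
All other components of $\bar u$ and $f(\bar u)$ vanish. As $\Gamma'=(F'-1)\gamma'$, the function $\bar u$ is a classical solution for $t<-1$.

\begin{observation}\label{restart}
Let $u$ be an admissible solution on $[-2,T)$, $T>0$, with data $\bar u(-2,\cdot)$. By {\rm(F2)}, $u=\bar u$ for $t<-1$. Since $\bar u(t,\cdot)\to\bar u(-1,\cdot)$ boundedly and a.e., the restriction of $u$ to $[-1,T)$ is an admissible solution with data $\bar u(-1,\cdot)$.
\end{observation}

\subsection{Setup}
Define
\begin{equation}\label{X}
X(x):=x_k\quad\text{for }(\tfrac23)^{k+1}\le x<(\tfrac23)^k,\ \ k\ge0,\qquad\qquad X(x):=0\quad\text{for }x\notin(0,1).
\end{equation}
In the rest of this section and in the next, $u$ is a bounded weak solution on $[t_0,T)$, with $0<T<1$, that satisfies \eqref{ineq} for $\eta$. We assume that one of the following holds.
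\begin{itemize}
\item[{\bf I.}] $t_0=-1$, the data are $\bar u(-1,\cdot)$, and $u$ is admissible.
\item[{\bf II.}] $t_0=-1$, the data are $v_\sigma=\sgn(x+\sigma)$ and $v_j=0$ for $j\in\cS$, and $u$ takes values in $\cK$.
\item[{\bf III.}] $t_0=0$, the data are $v_\sigma=\sgn x$, $v_0=X(x)$ and $v_j=0$ for $j\in\cS\setminus\{0\}$, and $u$ takes values in $\cK$.
\end{itemize}
We shall reach a contradiction in each case. In Cases I and II all signals $u^j$ vanish initially. In Case III we have $u^0(0,x)=X(x)$.

\subsection{The two shocks}
The signals do enter the fluxes $f^{\pm1}$. The next result shows that they can neither move nor spread the shocks.

\begin{proposition}\label{shocks}
In each of Cases I--III, and for $\sigma=\pm1$,
\[
w_\sigma\le-\tfrac12\quad\text{for }x<\sigma t,\qquad\qquad w_\sigma\ge\tfrac12\quad\text{for }x>\sigma t .
\]
On either side of the line $x=\sigma t$, and for $t>t_0$, $w_\sigma$ is a smooth solution of $w_t+(\sigma w+F(w))_x=0$.
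\end{proposition}

\begin{proof}
Fix $\sigma$, put $y=x-\sigma t$, and drop the index. Then $w_t+\cF_y=0$. Let $V$ be the entropy solution of $V_t+F(V)_y=0$ with
\[
V(t_0,y)=\min\big(w(t_0,y),-\tfrac12\big).
\]
It takes values in $[-1,-\frac12]$ and is monotone in $y$. In Cases II and III, $V\equiv-1$.

\smallskip
{\em Step 1: $V$ is smooth for $y<0$, $t>t_0$.} Only Case I needs an argument. For $|\xi|>\frac12$ concavity gives $\xi W_0'(\xi)/W_0(\xi)<1$. So $\xi/W_0(\xi)$ increases strictly with $|\xi|$, from $1$ to $\infty$. For $\xi<-\frac12$, the characteristic \eqref{char} lies in $y<0$ exactly when $t+2<\xi/W_0(\xi)$, and then $1-(t+2)W_0'(\xi)>0$. Hence \eqref{char} defines a smooth solution in the whole quadrant $\{y<0,\ t>-1\}$. Since $F'>0$ on $[-1,-\frac12]$, the line $y=0$ is an outflow boundary, and Kru\v zkov's $L^1$ estimate identifies this solution with $V$ in the quadrant.

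\smallskip
{\em Step 2: comparison.} We claim that
\begin{equation}\label{sandwich}
V(t,y)\le w(t,y)\le-V(t,-y)\qquad\text{a.e.}
\end{equation}
In Cases II and III this is the assumption $u\in\cK$. In Case I let $m:=\min(w,-\frac14)$. For $k\le-\frac14$ the function $(k-m)^+=(k-w)^+$ is a limit of the entropies in Observation \ref{walls}(2), so \eqref{semi} holds. For $k>-\frac14$ the inequality \eqref{semi} is the same as for $k=-\frac14$. By (F1) and (F3), $w\ge m\ge V$. The upper bound follows by applying the same argument to $-w(t,-y)$, since $F$ is even and the data are odd.

\smallskip
{\em Step 3: conservation.} From \eqref{sandwich}, \eqref{mir} and the form of $F$ on $[-1,1]$ we get
\[
\cF(t,y)\ge\min\big\{F(V(t,y)),\,F(V(t,-y))\big\}.
\]
The function $w-V$ is nonnegative and vanishes initially for $y<0$. By (F2) it also vanishes for all sufficiently negative $y$. We test the equation $(w-V)_t+(\cF-F(V))_y=0$ with $\rho_h(y):=\min\{1,(-y)^+/h\}$. For a.e.\ $t$,
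\begin{align*}
\int\rho_h\,(w-V)(t,y)\,dy&=-\frac1h\int_{t_0}^t\!\int_{-h}^0\big(\cF-F(V)\big)\,dy\,ds\\
&\le\frac1h\int_{t_0}^t\!\int_{-h}^0\big|F(V(s,y))-F(V(s,-y))\big|\,dy\,ds .
\end{align*}
The Rankine--Hugoniot condition for $V$ on the line $y=0$ says that $F(V(s,0-))=F(V(s,0+))$ for a.e.\ $s$. So the right-hand side tends to $0$ with $h$, and $w=V$ for $y<0$. By symmetry, $w(t,y)=-V(t,-y)$ for $y>0$.
\end{proof}

\subsection{The signals}
The lines $x=\pm t$ divide the strip $t_0<t<T$ into a left, a right, a past and a future sector:
\[
\Sigma_{\mathsf L}=\{x<-|t|\},\qquad\Sigma_{\mathsf R}=\{x>|t|\},\qquad\Sigma_{\mathsf P}=\{t<-|x|\},\qquad\Sigma_{\mathsf F}=\{t>|x|\}.
\]
In Case III the past sector is empty. By Proposition \ref{shocks}, in each sector the solution is in the regime \eqref{table} of the same name.

\begin{proposition}\label{signals}
In each sector, every passive signal $u^i$ is a function of $x-it$, and the active signals satisfy \eqref{slave}.
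\end{proposition}

\begin{proof}
A passive signal satisfies $u^i_t+iu^i_x=0$ in a convex open set, so it is a function of $x-it$ there. Consequently $(u^i)^2$ satisfies the same equation. By Proposition \ref{shocks}, the terms containing $w_{\pm1}$ in the definitions of $\zeta$ and $\mu$ also satisfy a conservation law in each sector. The entropy inequality for $\eta$ therefore reduces to
\[
\zeta_t+\mu_x\le0\qquad\text{in each sector.}
\]
There are no active signals in $\Sigma_{\mathsf F}$. On the bases of the other sectors the active $v_j$ vanish. So by (F1), $\zeta\to0$ in $L^1_{loc}$ as $t\downarrow t_0$.

Let $\rho\ge0$ be smooth, bounded, nondecreasing, and zero in a neighborhood of $(-\infty,0]$. For $N>0$ consider the Lipschitz weights
\[
\varphi=\begin{cases}
\rho(x-|t|)\,\rho(N-x-15t)&\text{in }\Sigma_{\mathsf R},\\
\rho(-x-|t|)\,\rho(N+x-15t)&\text{in }\Sigma_{\mathsf L},\\
\rho(x-t)\,\rho(-x-t)&\text{in }\Sigma_{\mathsf P}.
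\end{cases}
\]
Proposition \ref{reduced} gives $\zeta\varphi_t+\mu\varphi_x\le0$ in each case. Hence $\int\zeta\varphi\,dx$ is essentially nonincreasing in $t$. It is nonnegative and tends to $0$ as $t\downarrow t_0$, so it vanishes. As $\rho$ and $N$ are arbitrary, $\zeta=0$ a.e.\ in the three sectors, and \eqref{slave} follows.
\end{proof}

\section{Completion of the proofs of Theorems \ref{main} and \ref{second}}\label{completion}

\subsection{The reflection laws}
By Proposition \ref{signals}, in each sector every signal and its flux are finite sums of bounded functions of $x-it$ with $i\ne\pm1$. They therefore have strong $L^1_{loc}$ traces on the rays $x=\pm t$, and the Rankine--Hugoniot conditions hold a.e.\ on these rays. On a ray $x=\sigma t$ they say the following.
\begin{itemize}
\item A signal that is passive on both sides has equal traces.
\item If $j$ is active on one side, and hence passive on the other, then by \eqref{slave}
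\begin{equation}\label{RH}
(j-\sigma)\,u^j=\sum_{i\in\cS}(i-\sigma)\,g_{j,i}(u^i)-8x_1\mathbf 1_{\{j=-9\}}.
\end{equation}
Here $u^j$ is the trace from the side on which $j$ is passive, and the $u^i$ are the traces from the side on which $j$ is active.
\end{itemize}
Below, a trace of a signal always means the trace from a side on which it is passive. Inserting \eqref{g} in \eqref{RH}, we obtain
\begin{align}
u^{-9}&=G(u^{11}),\qquad u^0=\Pi(u^{11}) &&\text{on }x=-t,\ t<0,\label{r1}\\
u^{11}&=\Pi(u^{-9}) &&\text{on }x=t,\ t<0,\label{r2}\\
u^{-3}&=\Pi(u^3)+A(u^0),\qquad u^{-2}=\Pi(u^3)+B(u^0) &&\text{on }x=t,\ t>0,\label{r3}\\
u^3&=\Phi(u^{-3}-5)+\Phi(5-u^{-2}) &&\text{on }x=-t,\ t>0.\label{r4}
\end{align}
A line with speed $i$, $|i|>1$, crosses $\Sigma_{\mathsf F}$ from one shock to the other while $t$ is multiplied by $\frac{|i|+1}{|i|-1}$. It crosses $\Sigma_{\mathsf P}$ while $|t|$ is divided by the same factor. For $|i|=2,3,9,11$ the factors are $3,\,2,\,\frac54,\,\frac65$. All identities below hold almost everywhere, and this is preserved under these dilations.

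\subsection{Before the crossing}
We claim that
\begin{equation}\label{memory}
u^0(t,x)=X(x)\qquad\text{in }\Sigma_{\mathsf R}\cap\{x<1\}.
\end{equation}
In $\Sigma_{\mathsf R}$ the signal $u^0$ is passive, so it depends on $x$ alone. In Case III the claim follows from the data.

In Cases I and II, let $P(r)$ be the trace of $u^{11}$ at $(t,x)=(-r,r)$, and let $Q(r)$ be the trace of $u^{-9}$ at $(-r,-r)$, for $0<r<1$. Both signals are passive in $\Sigma_{\mathsf P}$ and vanish at $t=-1$. Together with \eqref{r1} and \eqref{r2} this gives
\[
Q=0\ \text{ on }(\tfrac45,1),\qquad P=0\ \text{ on }(\tfrac56,1),\qquad Q(\tfrac45r)=G(P(r)),\qquad P(\tfrac56r)=\Pi(Q(r)).
\]
Hence $P=0$ on $(\frac23,1)$. Since $G$ takes values in $[1,2]$, we also have $P(\frac23r)=G(P(r))$. By \eqref{G} and \eqref{X}, $P=X$ on $(0,1)$. The second relation in \eqref{r1} now gives \eqref{memory}.

\subsection{After the crossing}
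Let $z(t)$ be the trace of $u^3$ at $(t,-t)$, for $0<t<T$. It is a bounded measurable function. All signals are passive in $\Sigma_{\mathsf F}$. By \eqref{r3} and \eqref{memory}, the traces of $u^{-3}$ and $u^{-2}$ at $(t,-t)$ are
\[
u^{-3}=\Pi\big(z(t/4)\big)+A\big(X(t/2)\big),\qquad u^{-2}=\Pi\big(z(t/6)\big)+B\big(X(t/3)\big).
\]
Suppose $(\frac23)^{k+1}<t/3<(\frac23)^k$. Since $t<1$ we have $k\ge2$. Then $X(t/3)=x_k$ and $X(t/2)=x_{k-1}$, so \eqref{AB} and \eqref{r4} give
\[
z(t)=\Phi\Big(\Pi\big(z(t/4)\big)-5d_k\Big)+\Phi\Big(5(1-d_k)-\Pi\big(z(t/6)\big)\Big).
\]
Recall that $|\Pi|\le3$ and that $\Phi$ is supported in $(-2,2)$. So the second term vanishes if $d_k=0$, and the first vanishes if $d_k=1$. In particular $|z|\le1$, whence $\Pi(z)=z$. Thus
\[
z(t)=\Phi\big(z(t/4)\big)\quad\text{if }d_k=0,\qquad\qquad z(t)=\Phi\big(-z(t/6)\big)\quad\text{if }d_k=1 .
\]
Put $Z(\tau):=z(3\cdot4^{-\tau})$. Since $4^\beta=6$ and $4^\ell=\frac32$, the function $Z$ is a measurable solution of \eqref{Z} on $(\log_4(3/T),\infty)$ with values in $[-1,1]$. This contradicts Theorem \ref{nosol}. Hence none of Cases I--III can occur.

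\subsection{Conclusion}
\begin{proof}[Proof of Theorem \ref{second}]
After a shift of time, parts (i) and (ii) are the impossibility of Cases II and III. By Observation \ref{walls}, an admissible solution with these data would be bounded and would take values in $\cK$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Parts (a)--(c) are contained in Proposition \ref{props} and Observation \ref{walls}. By Observation \ref{restart} and the impossibility of Case I, the smooth data $\bar u(-2,\cdot)$ have no admissible solution on $[-2,T)$ for any $T>0$.

These data equal constants $u_\pm$ for $\pm x\ge3$. Let $u_0$ be a smooth function equal to $\bar u(-2,\cdot)$ for $x\le2N$ and to $u_-$ for $x\ge2N+1$, where $N:=3c+4$ and $c$ is the speed in (F2). Suppose $u$ is an admissible solution with data $u_0$ on $[-2,T)$. We may assume $0<T<1$. By (F2), $u=u_+$ in the strip $|x-N|<1$. Replacing $u$ by $u_+$ for $x>N$ then gives an admissible solution with data $\bar u(-2,\cdot)$, which is impossible. Shifting time by $2$ proves (d).
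\end{proof}

\section{Examples and remarks}\label{exs}

\begin{example}({\sc Vanishing viscosity})
Take the system and the data of Theorem \ref{main}. Since $f$ is globally Lipschitz, \eqref{visc} has a global smooth solution $u^\varepsilon$ for each $\varepsilon>0$. By (c) these solutions lie in a fixed cube. An a.e.\ limit on $(0,T)\times\RR$ would be admissible. So for $T>2$ there is no sequence $\varepsilon_k\downarrow0$ along which $u^{\varepsilon_k}$ converges in $L^1_{loc}((0,T)\times\RR)$.

Subsequences do generate global measure-valued solutions in the sense of \cite{dp2}. Each of them fails to be a Dirac mass on a set of positive measure. Thus one fixed smooth initial function can produce oscillations that survive the inviscid limit. The same argument rules out strong convergence for any bounded approximations that are consistent with the inequalities \eqref{ineq}.
\end{example}

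\begin{example}({\sc Larger systems})
Adjoin decoupled linear equations with speeds $12,13,\dots$. Every entropy of the $8\times8$-system is an entropy of the enlarged system. Hence the answer to Problem \ref{prob} is negative for every $n\ge8$.
\end{example}

\begin{remark}({\sc Scope})
The flux and the data are specially built, the two shocks are strong, and we do not require the characteristic fields to be genuinely nonlinear or linearly degenerate. We make no claim about particular physical systems, about generic data, or about $2\le n\le7$. Besides $\eta$, the proof uses the entropies of Observation \ref{walls} or, in Theorem \ref{second}, the constraint $u\in\cK$. It does not exclude weak solutions that satisfy the inequality for $\eta$ but violate these further conditions. Such solutions could not be limits of \eqref{visc}.

What the theorems show is that a general existence theory for large data cannot rest on strict hyperbolicity, a convex entropy and $L^\infty$ bounds alone.
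\end{remark}

\end{document}
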